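\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[left=2.6cm,right=2.6cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Div}{div}
\newcommand{\claim}[2]{\medskip\noindent{\bf Claim~#1:} {\it #2}\par\smallskip\noindent{\it Proof.}}

\title[Black Saturns in higher dimensions]{Black Saturns and the phase diagram of vacuum black holes in six and more dimensions}
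\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every spacetime dimension $D\geqslant6$ the vacuum Einstein equations have stationary, asymptotically flat solutions with any finite number $N+1\geqslant 2$ of horizon components. They are black Saturns: a spherical black hole in equilibrium with $N$ concentric black rings. For $N\geqslant2$ the mass, the angular momentum and the total horizon area can be prescribed freely, provided that the area is less than that of the Schwarzschild black hole of the same mass. This confirms a conjecture of Emparan, Harmark, Niarchos, Obers and Rodr\'iguez. For $N=1$ the same holds outside a discrete set of area ratios. We also construct black Saturns in thermal equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Motivation.}
The balance problem of general relativity asks whether several black holes can rest in equilibrium in an asymptotically flat solution of
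\begin{equation}\label{eq:vac}\tag{$\mathcal V_D$}
\Ric(g)=0 .
\end{equation}
In spacetime dimension $D=4$ the known theorems all say no \cite{BM,HKWX,HLZ}. For $D=5$ the answer is yes: Elvang and Figueras \cite{EF} found the \emph{black Saturn}, a spherical black hole encircled by a rotating black ring. Their construction uses the integrability of \eqref{eq:vac} in the presence of $D-2$ commuting Killing fields, and asymptotically flat black holes with $D\geqslant6$ cannot have so many.

In 2007, Emparan, Harmark, Niarchos, Obers and Rodr\'iguez \cite[\S8.3 and Figure~6]{EHNOR} conjectured that Saturns and multiple rings nevertheless exist for all $D\geqslant6$. They further predicted that, at fixed mass $M$, solutions cover the whole strip
\[
J\in\R,\qquad 0<A<A_S(M)
\]
of angular momenta $J$ and total horizon areas $A$, where $A_S(M)$ is the area of the Schwarzschild--Tangherlini horizon. We prove these predictions.

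\medskip
\noindent{\bf Setting and notation.}
Write $D=n+4$ with $n\geqslant2$. Points of $\R^{n+3}=\R^2\times\R^{n+1}$ are written $(xe^{i\psi},y)$ with $x\geqslant0$, and $\rho^2=x^2+|y|^2$.

\begin{definition}\label{def:saturn}
Let $\Sigma$ be the complement in $\R^{n+3}$ of a closed ball and of $N$ closed solid rings $\Sp^1\times\overline{B}{}^{\,n+2}$, all disjoint. A \emph{black Saturn with $N$ rings} is a smooth Lorentzian solution $g$ of \eqref{eq:vac} on $\R_t\times\Sigma$ such that:
\begin{enumerate}[label={\rm(\roman*)},leftmargin=2.5em]
\item $g$ is invariant under translations of $t$ and under $SO(2)\times O(n+1)$;
\item in suitable coordinates at infinity, $g$ differs from the Minkowski metric by $O(\rho^{-n-1})$, with the corresponding decay of derivatives;
\item the slices $\{t=\mathrm{const}\}$ are spacelike Cauchy hypersurfaces;
\item at each component $H_j$ of $\partial\Sigma$, the metric extends smoothly across a bifurcate Killing horizon of $\partial_t+\Omega_j\partial_\psi$ with surface gravity $\kappa_j>0$.
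\end{enumerate}
\end{definition}

Thus $H_0\cong\Sp^{D-2}$, $H_1,\dots,H_N\cong\Sp^1\times\Sp^{D-3}$, and there are no conical singularities. The mass $M$ and the angular momentum $J$ are the Komar integrals at infinity, with Newton's constant equal to one. The total area of the $H_j$ is $A$. With $\omega_k=|\Sp^k|$,
\[
A_S(M)=\omega_{n+2}\left(\frac{16\pi M}{(n+2)\,\omega_{n+2}}\right)^{\frac{n+2}{n+1}}.
\]

\medskip
\noindent{\bf Main results.}

\begin{theorem}[The phase diagram]\label{thm:strip}
Let $D\geqslant6$ and $N\geqslant2$. For all $M>0$, $J\in\R$ and $A\in(0,A_S(M))$ there are infinitely many pairwise non-isometric black Saturns with $N$ rings, mass $M$, angular momentum $J$ and total horizon area $A$.

The same is true for $N=1$ if $A/A_S(M)$ avoids a discrete subset of $(0,1)$ that depends only on $D$.
\end{theorem}

The value $J=0$ is allowed. In particular, every Schwarzschild--Tangherlini black hole with $D\geqslant6$ shares its conserved charges with equilibria having any number of horizons.

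Next we place rings around a given black hole. Let $\bar g_{a,b}$ be the singly spinning Myers--Perry metric with horizon radius $b$ and rotation parameter $ab$; see \eqref{eq:MP}. The dimensionless spin $a$ may be any real number.

\begin{theorem}[Rings around a Myers--Perry black hole]\label{thm:rings}
For $D\geqslant6$ there is a closed discrete set $\mathcal S\subset\R\setminus\{0\}$ with the following property. Let $a\notin\mathcal S$. Let $C_1,\dots,C_N$ be distinct circles $\{x=x_j,\ y=0\}$ in the exterior of $\bar g_{a,1}$, each traversed by a timelike circular geodesic. Then for every small $\eps>0$ there is a black Saturn $g_\eps$ whose rings are tubes of radius comparable to $\eps$ around the $C_j$. Away from these circles, $g_\eps\to\bar g_{a,1}$ in $C^\infty_{\rm loc}$ as $\eps\to0$.
\end{theorem}

For $a=0$ the hypothesis says that the circles lie outside the photon sphere. Our last result establishes another phase proposed in \cite{EHNOR}.

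\begin{theorem}[Thermal equilibrium]\label{thm:thermal}
For every $D\geqslant6$ there are infinitely many pairwise non-homothetic black Saturns with one ring such that $\kappa_0=\kappa_1$ and $\Omega_0=\Omega_1$.
\end{theorem}

\medskip
\noindent{\bf Ideas of the proofs.}
We work with metrics invariant under $(t,\psi)\mapsto(-t,-\psi)$. For these, the DeTurck form of \eqref{eq:vac} is elliptic even in ergoregions, and a local Wick rotation turns each horizon into a set of interior points.

The first task is to invert the linearized operator on the central black hole. At zero spin we do this by a mode analysis. Analytic dependence on $a$ then gives invertibility outside a discrete set of spins. We glue thin boosted black strings into this background. Each string contributes one obstruction, whose leading term is the radial force on it, and its boost is chosen to cancel that force.

Our estimates are uniform as the radius $b$ of the central hole ranges from the size of the circles down to the thickness $\eps$ of the rings. This lets us prescribe the charges. If $b^{n+2}\sim\eps^n$, a ring contributes to $J$ but hardly to $M$ or $A$; this is the mechanism found for $D=5$ by Elvang, Emparan and Figueras \cite{EEF}. If $b^{n+1}\sim\eps^n$, counter-rotating rings can carry any fraction of the mass with negligible area. In that regime the central hole need not spin, so no exceptional set appears.

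\medskip
\noindent{\bf Related results.}
Explicit rotating vacuum black holes were found by Myers and Perry \cite{MP} in all dimensions. In dimension five there are also the black ring \cite{ER}, the di-ring \cite{IM} and the black Saturn, whose regularity is studied in \cite{CES}. For $D\geqslant6$, thin rings were constructed to first order by matched asymptotics in \cite{EHNOR}, and rings were found numerically in \cite{KKR,DSW}. Multiple rings were studied in the blackfold approximation \cite{EHNO} by Emparan and Figueras \cite{EmF}. See \cite{Ar,ABMT} for recent work on Saturns with further spins or charges. Our ansatz near a ring is that of \cite{EHNOR}, and our balancing condition is Carter's equation \cite{Ca} for the stress tensor used there. We know of no published existence proof for an asymptotically flat vacuum solution with disconnected horizon and $D\geqslant6$.

The elliptic formulation comes from numerical relativity \cite{HKW,AKW}, and we remove the gauge term with an identity of Figueras and Wiseman \cite{FW}. The perturbative uniqueness of the Schwarzschild--Tangherlini metric is known \cite{IK,Ko}; we prove it in the form that we need. With a positive cosmological constant, several black holes have been glued by Hintz \cite{Hi} and, in the static case, by McCormick \cite{Mc}. The latter also inserts small black holes into the exterior of a large one by using its infinitesimal rigidity.

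\medskip
\noindent{\bf Open problems.}
We have not removed the exceptional area ratios for $N=1$. The set $\mathcal S$ is probably nonempty, in view of the zero modes found numerically in \cite{DFMSE}. Our rings are thin, so the conjectured mergers of Saturns with pinched black holes \cite{EHNOR} are out of reach. We make no claim about uniqueness or dynamical stability.

\medskip
\noindent{\bf Organization.}
The elliptic problem is set up in \S\ref{sec:reform}, and its linearization at the model solutions is studied in \S\ref{sec:linear}. The gluing is carried out in \S\ref{sec:glue}. The three theorems are deduced in \S\ref{sec:proofs}.

\medskip
\noindent{\bf Notation.}
\begin{itemize}[leftmargin=2em,itemsep=2pt]
\item[--] $\mathring g_k$ is the round metric of $\Sp^k$;
\item[--] $\Ein$ is the Einstein tensor, and $\Ric'_g$, $\Ein'_g$, $\Ein''_g$ are variations at $g$;
\item[--] $\Delta_L=-\nabla^c\nabla_c+\text{curvature}$ is the Lichnerowicz operator;
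\item[--] $\chi$ is a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}

\section{Reformulation as an elliptic problem}\label{sec:reform}

\subsection{Block metrics and horizons}
A \emph{block tensor} is a symmetric $2$-tensor invariant under $O(n+1)$, under translations of $t$ and $\psi$, and under $(t,\psi)\mapsto(-t,-\psi)$. A \emph{block metric} is a Lorentzian block tensor for which the slices of $t$ are spacelike. It has the form
\begin{equation}\label{eq:block}
g=G+\gamma,\qquad G=-V^2\ud t^2+P^2(\ud\psi-\varpi\,\ud t)^2,
\end{equation}
where $\gamma$ is a Riemannian metric on the base $B=\Sigma/SO(2)$ and $V,P,\varpi$ are functions on $B$. In our constructions $B$ is a half-space of dimension $n+2$ with a half-ball and $N$ balls removed, so it is simply connected.

Each boundary component $H$ will come with a collar, a defining function $\varrho^2$, and numbers $\kappa>0$ and $\Omega$. Choose linear coordinates $(\vartheta,\phi)$ in the $(t,\psi)$-plane with
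\[
\partial_\vartheta=\kappa^{-1}(\partial_t+\Omega\,\partial_\psi).
\]
At $H_0$ we take $\vartheta=\kappa t$ and $\phi=\psi-\Omega t$. The substitution $\ud\vartheta=i\,\ud\tau$ turns a block tensor $h$ into a complex tensor $h^\star$. The coefficients do not depend on $\vartheta$, so this substitution commutes with all natural differential operators.

Regard $(\varrho,\tau)$ as polar coordinates on a small disc $\mathbb D$, and $\phi$ as the coordinate along the rotation orbits of $H$. We call $\mathbb D\times H$ the \emph{horizon chart}. Regularity of $h$ at $H$ means regularity of $h^\star$ in this chart. A smooth block metric is \emph{regular} if, at every $H$, the tensor $g^\star$ is smooth and is positive definite along $\{0\}\times H$.

Such a metric satisfies Definition~\ref{def:saturn}(iv). Indeed, by rotation invariance and Whitney's theorem on even functions,
\[
g=A_1(\ud\varrho^2-\varrho^2\ud\vartheta^2)+A_2(\varrho\,\ud\varrho)^2+\varrho\,\ud\varrho\cdot\alpha_1+\varrho^2\ud\vartheta\cdot\alpha_2+g_H .
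\]
Here the functions $A_i$, the $1$-forms $\alpha_i$ and the metric $g_H$ on $H$ depend smoothly on $\varrho^2$, and $A_1>0$ at $\varrho=0$. This expression is smooth and nondegenerate in the Kruskal coordinates $\varrho e^{\vartheta}$ and $-\varrho e^{-\vartheta}$. At a ring, $\vartheta$ will differ from $\kappa t$ by a multiple of $\phi$, which amounts to a smooth change of Kruskal coordinates.

\subsection{The model solutions}
Put $x=\rho\sin\alpha$ and $|y|=\rho\cos\alpha$. The Myers--Perry metric \cite{MP} on $\{\rho>b\}$ is
\begin{equation}\label{eq:MP}
\begin{split}
\bar g_{a,b}={}&-\ud t^2+\frac{(1+a^2)b^{n+1}}{\rho^{n-1}\Pi}\big(\ud t-ab\sin^2\!\alpha\,\ud\psi\big)^2+\frac{\Pi}{\Xi}\,\ud\rho^2+\Pi\,\ud\alpha^2\\
&+(\rho^2+a^2b^2)\sin^2\!\alpha\,\ud\psi^2+\rho^2\cos^2\!\alpha\;\mathring g_n,
\end{split}
\end{equation}
where $\Pi=\rho^2+a^2b^2\cos^2\alpha$ and $\Xi=\rho^2+a^2b^2-(1+a^2)b^{n+1}\rho^{1-n}$. It is a regular block metric with $\det G=-\Xi\sin^2\alpha$, $\varrho^2=\rho/b-1$, and
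\begin{equation}\label{eq:k0}
\kappa_0=\frac1b\Big(\frac1{1+a^2}+\frac{n-1}2\Big),\qquad\Omega_0=\frac{a}{b(1+a^2)}.
\end{equation}
It differs from the Minkowski metric by $O(\rho^{-2})$, and by $O(\rho^{-n-1})$ once $x$ is replaced by $(\rho^2+a^2b^2)^{1/2}\sin\alpha$. For $b=0$ it is the Minkowski metric.

The black string of radius $\delta$ is defined for $(T,Z,w)\in\R^2\times\R^{n+2}$, $s=|w|>\delta$, by
\begin{equation}\label{eq:string}
g^{\rm str}_\delta=-f\,\ud T^2+\ud Z^2+f^{-1}\ud s^2+s^2\,\mathring g_{n+1},\qquad f=1-(\delta/s)^n .
\end{equation}
Here $(T,Z)$ plays the role of $(t,\psi)$, and $O(n+1)$ is the stabilizer of the $w^1$-axis. The metric is Ricci-flat and regular, with $\varrho^2=s/\delta-1$, $\vartheta=nT/(2\delta)$ and $\phi=Z/\delta$.

\subsection{Function spaces}
Each domain will carry a length function $\ell$. We take $\ell=\rho$ for \eqref{eq:MP} and $\ell=s$ for \eqref{eq:string}. For a point $p$, let $|h|_{k,p}$ be the $C^{k,1/2}$ norm of the components of $h$ on a neighborhood of $p$ of size comparable to $\ell(p)$, after lengths are divided by $\ell(p)$. We use the horizon chart where $\varrho$ is less than a small fixed constant, and Cartesian coordinates elsewhere. The Banach spaces $\X$ and $\Y$ of block tensors are defined by the norms
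\[
\|h\|_\X=\sup_p\ell(p)\,|h|_{2,p},\qquad\|h\|_\Y=\sup_p\ell(p)^3\,|h|_{0,p}.
\]

We use two standard properties of the Newton potential in $\R^d$, $d\geqslant4$; compare \cite{Ba}.
\begin{enumerate}[label={\rm(N\arabic*)},leftmargin=3em]
\item On $\R^d\setminus\{0\}$ with $\ell=|z|$, the Laplacian is an isomorphism for the two norms above.
\item If $v\to0$ at infinity and $\Delta v=O(|z|^{-2-\sigma})$ with $0<\sigma\neq d-2$, then $v=O(|z|^{-\min(\sigma,d-2)})$.
\end{enumerate}
We have $d=n+3$ for \eqref{eq:MP} and $d=n+2$ for \eqref{eq:string}.

\subsection{The gauge-fixed equation}\label{sec:gauge}
Given a regular block metric $g_0$, set
\[
\mathcal E(g)=\Ric(g)-\tfrac12\mathcal L_Wg,\qquad W^c=g^{de}\big(\Gamma(g)^c_{de}-\Gamma(g_0)^c_{de}\big).
\]
For a block metric $g$, the field $W$ is tangent to $B$ and $\mathcal E(g)$ is a block tensor. The principal part of $\mathcal E$ is $-\frac12g^{cd}\partial_c\partial_d$, and its linearization at $g_0$ is $L_{g_0}=\frac12\Delta_L$.

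These operators are elliptic on block tensors. In a horizon chart, the real part of $(g^\star)^{-1}$ is positive definite, so they are strongly elliptic. In a Cartesian chart, $t$-derivatives vanish, and the spatial part of $g^{-1}$ is the inverse of the induced metric minus $V^{-2}\varpi^2\,\partial_\psi\otimes\partial_\psi$. On the Cartesian components of an invariant tensor, $\partial_\psi$ acts as an operator of order zero, so the last term is of lower order.

Schauder theory therefore applies everywhere. In the same way, taking real parts in the horizon charts, $\Box_g+W$ acts on real invariant functions as a real elliptic operator without term of order zero. It obeys the strong maximum principle, with horizon points counted as interior points.

\begin{lemma}[Removal of the gauge]\label{lem:gauge}
Let $g_0$ and $g$ be regular block metrics on $\R\times\Sigma$. Assume that for large $\rho$ we have $g_0=\bar g_{a,b}$ and $|g-g_0|_{2,p}=O(\rho^{-1})$. If $\mathcal E(g)=0$, then $g$ is a black Saturn.
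\end{lemma}

\begin{proof}
For large $\rho$, the tensor $h=g-g_0$ satisfies $|\Delta h|\leqslant C\rho^{-3}|h|_{2,p}$. Repeated use of (N2) and Schauder estimates gives $\partial^ih=O(\rho^{-n-1-i})$. This proves (ii), and shows that $v=\Div W+|W|^2$ is $O(\rho^{-n-3})$.

The contracted Bianchi identity gives $\Box W+\Ric(W)=0$. Contracting with $W$, taking the divergence, and adding the results, one obtains the identity \cite[(19)]{FW}
\[
\Box v+W(v)=\tfrac12F_{cd}F^{cd},\qquad F_{cd}=\nabla_cW_d-\nabla_dW_c .
\]
The right side is nonnegative because $F$ has only base components. Hence $v\equiv0$ or $v<0$. For large $\rho$ we have $(\Box+W)\rho^{-n-2}>0$, so $v<0$ would imply $v\leqslant-c\rho^{-n-2}$ by comparison. This contradicts the decay of $v$. Thus $v=0$ and $F=0$.

It follows that $W=\nabla u$ for an invariant function $u$ that has a limit at infinity. Since $\Box e^u=e^uv=0$, the function $u$ is constant. So $W=0$ and $\Ric(g)=0$.

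It remains to check (iii). Along a causal curve parametrized by $t$, the speed in $B$ is at most $V$. The function $V$ is bounded, and is at most a constant times the distance to the horizons. The curve therefore stays in a compact subset of $\Sigma$ for bounded $t$, and every inextendible causal curve meets every slice.
\end{proof}

\begin{remark}
The double of $\{t=0\}$ across the bifurcation surfaces is a smooth vacuum initial data set. Its Cauchy development extends $g$ through the horizons as a vacuum metric.
\end{remark}

\section{Linear theory on the models}\label{sec:linear}

\subsection{Static perturbations}
For $k\geqslant3$, let $\mathcal M_k=\R^2\times\Sp^k$ carry the Riemannian Schwarzschild metric
\[
g=f\,\ud t^2+f^{-1}\ud r^2+r^2\mathring g_k,\qquad f=1-r^{1-k},
\]
where $t$ has period $4\pi/(k-1)$. Let $Y$ be a spherical harmonic of degree $m$, with eigenvalue $\mu=m(m+k-1)$. Then $u(r)Y$ is harmonic if and only if
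\begin{equation}\label{eq:u}
(r^kfu')'=\mu\,r^{k-2}u .
\end{equation}
The solutions that are smooth at $r=1$ form a line. For $m\geqslant1$, integration from $r=1$ shows that the nonzero ones are monotone and unbounded. For $m=1$ let $u_1$ be the one with $u_1=r+O(r^{2-k})$. Then $\nabla^2(u_1Y)$ is nonzero, trace-free, $O(r^{-k})$, and annihilated by $\Delta_L$.

\begin{lemma}[Static kernel]\label{lem:static}
Let $h$ be a smooth symmetric $2$-tensor on $\mathcal M_k$ with $\Delta_Lh=0$ and $\nabla^ih=O(r^{1-k-i})$ for all $i$. Assume that $h$ is invariant under translations and reflection of $t$, and under $O(k)$ or $O(2)\times O(k-1)$. Then $h=\nabla^2(u_1Y)$, where $Y$ is zero or an invariant spherical harmonic of degree one.
\end{lemma}

\begin{proof}
Since $g$ is Ricci-flat, the trace and the divergence of $h$ are annihilated by $\nabla^*\nabla$. They decay, so they vanish by the maximum principle. Hence $\Ric'_g(h)=0$.

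Expand $h$ in tensor harmonics on $\Sp^k$ and treat each component separately. Every invariant $1$-form on $\Sp^k$ is exact, so there are no components of vector type. A component of tensor type is $r^2v(r)\mathbb T$, where $\mathbb T$ is transverse and trace-free on $\Sp^k$ and $\mathring\nabla^*\mathring\nabla\mathbb T=\lambda\mathbb T$. The function $v$ solves \eqref{eq:u} with $\lambda+2>0$ in place of $\mu$; see \cite{IK}. It decays, so it vanishes.

A component of scalar type has the form
\[
h=2\big(pf\,\ud t^2+qf^{-1}\ud r^2+\varphi\,r^2\mathring g_k\big)Y+2\sigma\,\ud r\,\ud Y+2\upsilon\,(\mathring\nabla^2Y)^{\rm tf},
\]
where ${\rm tf}$ denotes the trace-free part. The coefficients are smooth functions of $r\geqslant1$ with $p(1)=q(1)$. For smooth $\zeta(r)$ and $\xi(r)$, the vector field $X=f\zeta Y\partial_r+\xi\mathring\nabla Y$ is smooth, and $\mathcal L_Xg$ has
\begin{equation}\label{eq:gaugeX}
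p=\tfrac12f'\zeta,\qquad\sigma=\zeta+r^2\xi',\qquad\upsilon=r^2\xi .
\end{equation}

Put $\nu=f'/(2f)$ and $v=p+(k-1)\varphi$. When the terms with $\sigma$ and $\upsilon$ are absent, the linearized Codazzi and Gauss equations of the level sets of $r$ read
\begin{align}
v'&=\Big(\nu+\frac{k-1}r\Big)q+\Big(\frac1r-\nu\Big)p\qquad(m\geqslant1),\label{eq:cod}\\
kf\,(rv'+r^2\nu\varphi')&=\mu v+k(k-1)(q-\varphi).\label{eq:gauss}
\end{align}

\claim{1}{If $m\geqslant2$, then $h=\mathcal L_Xg$ with $r^2\xi$ bounded.}
By \eqref{eq:gaugeX} we can remove $\upsilon$ and $\sigma$ using $\xi=O(r^{1-k})$ and $\zeta=O(r^{2-k})$. The new $p,q,\varphi$ are still $O(r^{1-k})$. The trace-free spherical part of $\Ric'_g(h)=0$ is $p+q+(k-2)\varphi=0$, that is, $q=\varphi-v$. With $S=fr^{k-2}v$, equation \eqref{eq:cod} becomes $2r^2S'=k(k-1)\varphi$. Then \eqref{eq:gauss} becomes
\[
r^2S''+(k+2)\,rS'=\Big(\frac\mu f-k\Big)S .
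\]
The coefficient on the right is positive, $S(1)=0$, and $S=O(r^{-1})$. By the maximum principle $S=0$, and so $p=q=\varphi=0$.

\claim{2}{If $m=1$, then $h=\mathcal L_Xg$. If $m=0$, then $h=0$.}
Now $\upsilon$ does not occur, and by \eqref{eq:gaugeX} we can remove $p$ and $\sigma$. Then $q(1)=0$. The equation $\Ric_{tt}=0$ says that $\log g_{tt}$ is harmonic, and its linearization gives $q'=k\varphi'$.

Let $m=1$. Then \eqref{eq:cod} yields $q=Cr^kf^{k/(2k-2)}$. The exponent of $f$ lies strictly between $0$ and $1$, so smoothness forces $C=0$. Hence $\varphi$ is constant, and what is left of $h$ is $-\varphi\,\mathcal L_{\mathring\nabla Y}g$.

Let $m=0$. Substituting $q=k(\varphi-\varphi(1))$ in \eqref{eq:gauss} gives a first order equation for $\varphi$ that is regular at $r=1$. So the solution is determined by $\varphi(1)$. The tensor $g$ is a solution with $\varphi(1)\neq0$. Therefore the original tensor is $h=cg+\mathcal L_Xg$ with $X=f\zeta\partial_r$. Its trace vanishes, which means that $2(r^kf\zeta)'=-(k+2)c\,r^k$. Thus $\zeta=O(r)$ and $h_{tt}\to c$ at infinity. This gives $c=0$, and then $\zeta=0$.

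\medskip
Finally let $m\geqslant1$ and $h=\mathcal L_Xg$. Since $h$ is transverse and trace-free, $\Div X=0$ and $\Div\ud X^\flat=0$. Here $\ud X^\flat=((r^2\xi)'-\zeta)\,\ud r\wedge\ud Y$, and the radial component of its divergence vanishes only if $\zeta=(r^2\xi)'$. So $X=\nabla(uY)$, where $u=r^2\xi$ is a smooth solution of \eqref{eq:u}. For $m\geqslant2$ it is bounded, hence zero. For $m=1$ it is a multiple of $u_1$.
\end{proof}

\subsection{The static models}
On the string $g^{\rm str}_1$ take $k=n+1$ and set
\[
U=u_1(s)\,w^1/s,\qquad K=\nabla^2U=O(s^{-n-1}).
\]
Integrals on the string are taken over $\{s>1\}\subset\R^{n+2}$ with the spacetime volume density.

\begin{proposition}\label{prop:static}
For $\bar g_{0,1}$, the operator $L:\X\to\Y$ is an isomorphism. For $g^{\rm str}_1$, its kernel is $\R K$ and its range is $\{e\in\Y:\int\langle e,K\rangle=0\}$.
\end{proposition}

\begin{proof}
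Both metrics are static, so $L$ preserves the splitting of a block tensor into its off-diagonal part ($h_{t\psi}$ or $h_{TZ}$) and the rest. The Wick rotation is globally defined. After dropping the factor $i$ from the off-diagonal part, we may regard $h$ as a real invariant tensor on $\mathcal M_{n+2}$ or on $\mathcal M_{n+1}\times\Sp^1_Z$.

On $\mathcal M_k$ we have $-\Delta r^{-1}=(k-2)r^{-3}+r^{-k-2}$. Solve Dirichlet problems on $\{r\leqslant R\}$ and use Kato's inequality with the barrier $r^{-1}$. Together with Schauder estimates, this shows that $\nabla^*\nabla:\X\to\Y$ is an isomorphism. The curvature term is a compact operator, so $L$ is Fredholm of index zero.

Let $Lh=0$ with $h\in\X$. By (N2), $\nabla^ih=O(\ell^{2-d-i})$. The off-diagonal part is automatically transverse and trace-free, so it solves the linearized Einstein equation. It is a variation of $\varpi$ in \eqref{eq:block}, and that equation is
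\[
\Div_\Sigma\big(V^{-1}P^2\nabla\varpi\big)=0 .
\]
Regularity gives $\varpi=O(\varrho^2)$ at the horizon. Multiply by $\varpi$ and integrate. The boundary terms vanish, and so $\varpi=0$.

On the string, $h_{ZZ}$ is a decaying harmonic function, hence zero. Lemma~\ref{lem:static} applies to what remains. No harmonic of degree one on $\Sp^{n+2}$ is invariant under $O(2)\times O(n+1)$, while the $O(n+1)$-invariant ones on $\Sp^{n+1}$ are the multiples of $w^1/s$. This determines both kernels. Integration by parts gives $\int\langle Lh,K\rangle=0$ for all $h\in\X$, and the index then determines both ranges.
\end{proof}

Fix $\Theta=\chi_0(s)K$, where $0\leqslant\chi_0\in C_c^\infty(2,3)$ is not zero. The tensor $K$ has no off-diagonal part and $K_{TT}\neq0$ where $w^1\neq 0$, so $\int\langle\Theta,K\rangle>0$. Hence, on the string,
\begin{equation}\label{eq:inner}
\Big\{h\in\X:\int\langle h,\Theta\rangle=0\Big\}\times\R\longrightarrow\Y,\qquad(h,c)\longmapsto Lh-c\,\Theta,
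\end{equation}
is an isomorphism.

\subsection{The rotating black hole}

\begin{proposition}[Generic nondegeneracy]\label{prop:MP}
The set $\mathcal S$ of those $a\in\R$ for which $L_{\bar g_{a,1}}:\X\to\Y$ is not an isomorphism is closed, discrete and symmetric, and $0\notin\mathcal S$.
\end{proposition}

\begin{proof}
The spaces depend on $a$ through \eqref{eq:k0}. To identify them, put $\tilde\chi=\chi(\rho/2)$ and consider the bundle automorphism that fixes the base directions and substitutes
\[
\ud t\mapsto\Big(1-\tilde\chi+\tilde\chi\,\frac{\kappa_0(a)}{\kappa_0(0)}\Big)\ud t,\qquad\ud\psi\mapsto\ud\psi-\tilde\chi\,\Omega_0(a)\,\ud t .
\]
It is smooth across $x=0$, it is the identity for large $\rho$, and it is the identity when read in the respective horizon charts. So it maps the spaces for spin $0$ onto those for spin $a$. Conjugating by it gives operators $L_a$ between fixed spaces. By \eqref{eq:MP} they depend real-analytically on $a$.

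Each $L_a$ is elliptic by \S\ref{sec:gauge} and is asymptotic to $-\frac12\Delta$. Schauder estimates and (N1) give
\[
\|h\|_\X\leqslant C\|L_ah\|_\Y+C\sup_{\rho\leqslant R}|h|
\]
for some $R$. Thus $L_a$ has finite-dimensional kernel and closed range. Its index is independent of $a$, and $L_0$ is invertible by Proposition~\ref{prop:static}. The analytic Fredholm theorem shows that $\mathcal S$ has no accumulation point in $\R$. The symmetry comes from $\psi\mapsto-\psi$.
\end{proof}

From now on fix a compact set $I\subset\R\setminus\mathcal S$ and numbers $1<x_1<\dots<x_N$. Let $a\in I$, $0<b\leqslant1$ and $\bar g=\bar g_{a,b}$. Near the base points $p_j=(x_j,0)$ these metrics, together with their limits at $b=0$, form a compact smooth family.

Let $w$ be affine coordinates centered at $p_j$ and orthonormal there for the base metric of $\bar g$. We take $w^1$ to be a positive multiple of $x-x_j$, and the other coordinates to be a positive multiple of $y$. Put
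\[
s_j=|w|,\qquad\ell=\min(\rho,s_1,\dots,s_N).
\]

\begin{lemma}[The punctured exterior]\label{lem:outer}
On $\{\rho>b\}$ with the circles over $p_1,\dots,p_N$ removed, and with this $\ell$, the operator $L_{\bar g}:\X\to\Y$ is an isomorphism. Its inverse is bounded uniformly in $a\in I$ and $b\in(0,1]$.
\end{lemma}

\begin{proof}
Without punctures and with $\ell=\rho$ this is Proposition~\ref{prop:MP}, since a dilation multiplies $\|h\|_\X$ and $\|Lh\|_\Y$ by the same factor.

On a small fixed ball around $p_j$, the operator $L_{\bar g}$ is a small perturbation of $-\frac12\Delta_w$ in the punctured norms. Given $e\in\Y$, (N1) and a Neumann series provide a solution of $L_{\bar g}h_j=e$ on a smaller fixed ball, with uniform bounds. Cut off the $h_j$ and subtract their images from $e$. The remainder vanishes on fixed balls around the $p_j$, so the unpunctured inverse applies to it. This gives a uniformly bounded right inverse.

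An element of the kernel is $O(s_j^{-1})$ near $p_j\in\R^{n+2}$. As $n>1$, it solves the equation across $p_j$ in the sense of distributions. It is therefore smooth there, and so it vanishes.
\end{proof}

\section{The gluing construction}\label{sec:glue}

\subsection{The approximate solution}
Fix $\Lambda>1$. For small $\eps>0$, the parameters are \emph{admissible} if
\begin{equation}\label{eq:adm}
a\in I,\qquad\eps/\Lambda\leqslant b\leqslant1,\qquad\eps/\Lambda\leqslant\eps_j\leqslant\Lambda\eps,\qquad|\beta_j|\leqslant\Lambda\qquad(1\leqslant j\leqslant N).
\end{equation}
All constants and error terms in this section are uniform over admissible parameters.

Let $V_j,P_j,\varpi_j$ be the values at $p_j$ of the functions in \eqref{eq:block} for $\bar g$. The vectors $e_0=(\partial_t+\varpi_j\partial_\psi)/V_j$ and $e_1=\partial_\psi/P_j$ are orthonormal at $p_j$. Define linear coordinates $(T,Z)$ in the $(t,\psi)$-plane by
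\[
\partial_T=\cosh\beta_j\,e_0+\sinh\beta_j\,e_1,\qquad\partial_Z=\sinh\beta_j\,e_0+\cosh\beta_j\,e_1 .
\]
Freezing the coefficients of $\bar g$ at $p_j$ gives $\eta=-\ud T^2+\ud Z^2+|\ud w|^2$. Let $g_j=g^{\rm str}_{\eps_j}$ in these coordinates. Its horizon has
\begin{equation}\label{eq:kj}
\kappa_j=\frac{nV_j}{2\eps_j\cosh\beta_j},\qquad\Omega_j=\varpi_j+\frac{V_j}{P_j}\tanh\beta_j .
\end{equation}

Let $\Sigma=\{\rho>b,\ s_j>\eps_j\text{ for all }j\}$, with the length function of Lemma~\ref{lem:outer}. Fix a small $s_*>0$. Set
\begin{equation}\label{eq:g0}
g_0=\eta+\Big(1-\chi\Big(\frac{s_j}{2\eps_j}\Big)\Big)(\bar g-\eta)+\chi\Big(\frac{s_j}{s_*}\Big)(g_j-\eta)\qquad\text{on }\{s_j\leqslant2s_*\},
\end{equation}
and $g_0=\bar g$ elsewhere. This is a regular block metric that equals a model near each horizon. In the rescaled charts, it and its inverse have uniformly bounded derivatives of every order.

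\begin{lemma}\label{lem:error}
$\|\Ric(g_0)\|_\Y\leqslant C\eps^2$.
\end{lemma}

\begin{proof}
Write $s=s_j$. In the rescaled norms, $\bar g-\eta=O(s)$ and $g_j-\eta=O(\eps^ns^{-n})$. On $\{4\eps_j\leqslant s\leqslant s_*\}$ the metric $g_0$ is $\eta$ plus these two tensors. Since $\eta$, $\bar g$ and $g_j$ are Ricci-flat, only cross terms remain, and
\[
|\Ric(g_0)|_{0,p}\leqslant Cs^{-2}\cdot s\cdot\eps^ns^{-n}.
\]
The same bound holds in the two cutoff regions, where $g_0-g_j=O(\eps)$ and $g_0-\bar g=O(\eps^n)$ respectively. Elsewhere $\Ric(g_0)=0$. Finally $\eps^ns^{2-n}\leqslant C\eps^2$, because $n\geqslant2$.
\end{proof}

\subsection{Solution modulo the obstructions}
Let $\Theta_j$ be the tensor whose components in the coordinates $(T,Z,w)$ at $p_j$ are $\eps_j^{-3}\Theta(w/\eps_j)$. Let $\X_\perp\subset\X$ be defined by $\int\langle h,\Theta_j\rangle=0$ for all $j$, the $j$-th integral being computed with $g_j$.

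\begin{proposition}[Uniform invertibility]\label{prop:lin}
For small $\eps$, the map
\[
\X_\perp\times\R^N\longrightarrow\Y,\qquad(h,c)\longmapsto L_{g_0}h-\sum_jc_j\Theta_j
\]
is an isomorphism with uniformly bounded inverse.
\end{proposition}

\begin{proof}
Choose cutoffs $\chi_j^-,\chi_j^0,\chi_j^+$ that are fixed functions of $\log s_j/\log\eps$. They pass from $1$ to $0$ as $s_j$ crosses $[\eps^{3/4},\eps^{5/8}]$, $[\eps^{5/8},\eps^{3/8}]$ and $[\eps^{3/8},\eps^{1/4}]$, respectively. Their commutators with our operators have norm $O(1/|\log\eps|)$ from $\X$ to $\Y$. Moreover, $L_{g_0}-L_{g_j}$ has norm $O(\eps^{1/4})$ on $\{s_j\leqslant\eps^{1/4}\}$, and so does $L_{g_0}-L_{\bar g}$ on the set where all $s_j\geqslant\eps^{3/4}$.

Given $e\in\Y$, use the rescaled form of \eqref{eq:inner} and Lemma~\ref{lem:outer} to solve
\[
L_{g_j}h_j-c_j\Theta_j=\chi_j^0e,\qquad L_{\bar g}h_0=\Big(1-\sum_j\chi_j^0\Big)e .
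\]
Then $h=(1-\sum\chi_j^-)h_0+\sum\chi_j^+h_j$ belongs to $\X_\perp$, and
\[
\|h\|_\X+|c|\leqslant C\|e\|_\Y,\qquad\Big\|L_{g_0}h-\sum_jc_j\Theta_j-e\Big\|_\Y\leqslant\frac{C}{|\log\eps|}\|e\|_\Y .
\]
A Neumann series gives surjectivity.

Conversely, let $(h,c)$ have image $e$. Apply the bound for \eqref{eq:inner} to $(\chi_j^0h,c_j)$, and Lemma~\ref{lem:outer} to $(1-\sum\chi_j^0)h$. This gives
\[
\|h\|_\X+|c|\leqslant C\|e\|_\Y+C|\log\eps|^{-1}\|h\|_\X,
\]
and the last term can be absorbed.
\end{proof}

\begin{proposition}\label{prop:nonlin}
For small $\eps$ and admissible parameters there is $(h,c)\in\X_\perp\times\R^N$ with
\begin{equation}\label{eq:proj}
\mathcal E(g_0+h)=\sum_jc_j\Theta_j,\qquad\|h\|_\X+|c|\leqslant C\eps^2 .
\end{equation}
For fixed $\eps$, both $c$ and $h$ depend continuously on the parameters, the latter in $C^2$ on each chart. If $c=0$, then $g=g_0+h$ is a black Saturn with surface gravities and angular velocities \eqref{eq:k0} and \eqref{eq:kj}.
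\end{proposition}

\begin{proof}
Write $\mathcal E(g_0+h)=\Ric(g_0)+L_{g_0}h+Q(h)$. Since $\ell\geqslant\eps/\Lambda$, we have $|h|_{2,p}\leqslant\Lambda\eps^{-1}\|h\|_\X$. Hence there is $\delta_0>0$ such that, on the ball of radius $\delta_0\eps$ in $\X$,
\[
\|Q(h)-Q(\tilde h)\|_\Y\leqslant C\eps^{-1}\big(\|h\|_\X+\|\tilde h\|_\X\big)\|h-\tilde h\|_\X .
\]
Decrease $\delta_0$ if necessary. By Lemma~\ref{lem:error}, Proposition~\ref{prop:lin} and the contraction principle, the equation has exactly one solution with $h$ in this ball, and it satisfies the bound in \eqref{eq:proj}.

The charts and $g_0$ vary smoothly with the parameters. Along a convergent sequence of parameters, a subsequence of the solutions converges in $C^2$ on each chart. The limit solves the limiting problem and has norm $O(\eps^2)$. Uniqueness identifies it, which proves continuity.

By elliptic regularity $h$ is smooth. As $|h|_{2,p}\leqslant C\eps$, the tensor $g$ is a regular block metric. If $c=0$, Lemma~\ref{lem:gauge} applies.
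\end{proof}

\subsection{The balancing condition}
Let $G$ be the $(t,\psi)$-block of $\bar g$, and write $\partial_1=\partial/\partial w^1$. Define
\begin{equation}\label{eq:F}
F_j(a,b,\beta_j)=(n+1)\,\partial_1G(\partial_T,\partial_T)-\partial_1G(\partial_Z,\partial_Z)\qquad\text{at }p_j .
\end{equation}
This function is continuous up to $b=0$, where
\begin{equation}\label{eq:Fflat}
F_j(a,0,\beta_j)=\frac2{x_j}\big(n\sinh^2\beta_j-1\big).
\end{equation}

\begin{proposition}[The force on a ring]\label{prop:force}
There is a constant $C_0>0$ such that $\eps_j^{-2}c_j-C_0F_j\to0$ as $\eps\to0$, uniformly over admissible parameters.
\end{proposition}

\begin{proof}
It suffices to consider a sequence $\eps\to0$ along which $a$, $b$, $\beta_j$ and $\eps_j^{-2}c_j$ converge. Call the last limit $\hat c$. Let $\mathsf A=w^i\partial_i\bar g(p_j)$ be the linear term in the Taylor expansion of the limiting background, in the coordinates $(T,Z,w)$. Let
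\[
\mathsf B=s^{-n}(\ud T^2+\ud s^2)
\]
be the leading term of $g^{\rm str}_1-\eta$.

\claim{1}{$\displaystyle\hat c\int\langle\Theta,K\rangle=\lim_{R\to\infty}\int_{s=R}\Ein''_\eta(\mathsf A,\mathsf B)(\partial_1,\partial_s)$.}
Divide lengths near $p_j$ by $\eps_j$. On compact sets, $g_0$ becomes $g^{\rm str}_1+\eps_j\tilde{\mathsf A}+o(\eps)$, where $\tilde{\mathsf A}=(1-\chi(s/2))\mathsf A$. By \eqref{eq:proj}, a subsequence of the rescaled tensors $h/\eps_j$ converges locally in $C^2$ to some $\hat h$ in the space $\X$ of the string. Dividing the rescaled equation by $\eps_j$ and passing to the limit, we obtain
\[
\Ric'(\tilde{\mathsf A})+L\hat h=\hat c\,\Theta
\]
on the string.

Pair this with $K=\nabla^2U$. The term with $\hat h$ drops out by Proposition~\ref{prop:static}. Since $K$ is trace-free, $\Ric'$ may be replaced by $\Ein'$. The tensor $\Ein'(\tilde{\mathsf A})$ is divergence-free and vanishes near the horizon. Therefore
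\[
\hat c\int\langle\Theta,K\rangle=\lim_{R\to\infty}\int_{s=R}\Ein'(\tilde{\mathsf A})(\nabla U,\mathbf n),
\]
where $\mathbf n$ is the outer unit normal. The components of $\mathsf A$ are linear, so $\Ein'_\eta(\mathsf A)=0$. Hence
\[
\Ein'(\tilde{\mathsf A})=\Ein''_\eta(\mathsf A,\mathsf B)+O(s^{-2n-1}),
\]
and the first term is homogeneous of degree $-n-1$. Since $\nabla U\to\partial_1$ at infinity, the claim follows.

\claim{2}{The limit in Claim~1 equals $\frac14\omega_{n+1}F_j$.}
With $X=-\frac1{2n}s^{1-n}\partial_s$ we have $\mathsf B=s^{-n}(\ud T^2+\frac1n|\ud w|^2)+\mathcal L_X\eta$. Modify $s^{-n}$ and $X$ inside the unit ball to a smooth function $q$ and a smooth vector field. This defines a smooth tensor $\tilde{\mathsf B}$ for all $w\in\R^{n+2}$.

The trace reversal of $q(\ud T^2+\frac1n|\ud w|^2)$ is $\frac qn((n+1)\ud T^2-\ud Z^2)$, which is divergence-free. So $\mathsf S=\Ein'_\eta(\tilde{\mathsf B})$ is compactly supported, with
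\[
\mathsf S=-\frac{\Delta q}{2n}\big((n+1)\,\ud T^2-\ud Z^2\big),\qquad\int\mathsf S\,\ud w=\frac{\omega_{n+1}}2\big((n+1)\,\ud T^2-\ud Z^2\big).
\]

For any metric $g$ independent of $T$ and $Z$, the contracted Bianchi identity gives
\[
\partial_i\big(\sqrt{-\det g}\,\Ein^i{}_1\big)=\tfrac12\sqrt{-\det g}\,\Ein^{cd}\,\partial_1g_{cd}.
\]
Apply this to $g=\eta+\lambda\mathsf A+\lambda'\tilde{\mathsf B}$, integrate over $\{s<R\}$, and take the coefficient of $\lambda\lambda'$. As $\Ein'_\eta(\mathsf A)=0$ everywhere and $\mathsf S=0$ on $\{s=R\}$, we get
\[
\int_{s=R}\Ein''_\eta(\mathsf A,\mathsf B)(\partial_1,\partial_s)=\frac12\int\mathsf S^{cd}\,\partial_1\mathsf A_{cd}\,\ud w=\frac{\omega_{n+1}}4F_j .
\]

The two claims prove the proposition, with $C_0=\omega_{n+1}/(4\int\langle\Theta,K\rangle)$.
\end{proof}

\subsection{Mass, angular momentum and area}
For the metric $g=g_0+h$, let $A_j$ be the area of $H_j$ and let $J_j$ be its Komar angular momentum. Whether or not $c=0$, define
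\begin{equation}\label{eq:smarr}
A=\sum_{j=0}^NA_j,\qquad J=\sum_{j=0}^NJ_j,\qquad M=\frac{n+2}{n+1}\sum_{j=0}^N\Big(\frac{\kappa_jA_j}{8\pi}+\Omega_jJ_j\Big).
\end{equation}
These depend continuously on the parameters. If $c=0$, the Komar forms are closed, and by Stokes' theorem $J$ and $M$ are the charges at infinity. The last identity is then Smarr's formula; see \cite{MP}.

\begin{lemma}\label{lem:charges}
As $\eps\to0$ and $b\to0$,
\begin{align*}
A&=\omega_{n+2}(1+a^2)\,b^{n+2}+o(b^{n+2})+O(\eps^{n+1}),\\
J&=\frac{\omega_{n+2}}{8\pi}\,a(1+a^2)\,b^{n+2}+\frac{n\,\omega_{n+1}}{16}\sum_{j=1}^Nx_j^2\,\eps_j^n\sinh2\beta_j+o(b^{n+2}+\eps^n),\\
M&=\frac{(n+2)\omega_{n+2}}{16\pi}(1+a^2)\,b^{n+1}+\frac{n(n+2)\omega_{n+1}}{8(n+1)}\sum_{j=1}^Nx_j\,\eps_j^n\cosh^2\beta_j+o(b^{n+1}+\eps^n).
\end{align*}
\end{lemma}

\begin{proof}
The numbers $A_j$ and $J_j$ are integrals over $H_j$ of expressions in the $1$-jet of $g$ in the horizon chart. In the rescaled chart, $g$ differs from its model by $O(\eps)$ in $C^2$. Hence $A_0$ and $J_0$ equal the Myers--Perry values, which are the first terms above, up to $O(\eps b^{n+2})$.

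On the $j$-th string, $\partial_\psi=P_j(\cosh\beta_j\,\partial_Z-\sinh\beta_j\,\partial_T)$. The field $\partial_Z$ is parallel, and $\partial_T$ has surface gravity $n/(2\eps_j)$. Therefore
\[
A_j=2\pi\omega_{n+1}P_j\,\eps_j^{n+1}\big(\cosh\beta_j+O(\eps)\big),\qquad J_j=\frac{n}{2\eps_j}\,\frac{A_j}{8\pi}\,P_j\big(\sinh\beta_j+O(\eps)\big).
\]
As $b\to0$ we have $(V_j,P_j,\varpi_j)\to(1,x_j,0)$. Now insert these values, \eqref{eq:k0} and \eqref{eq:kj} into \eqref{eq:smarr}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Rings around a given black hole}

\begin{proof}[Proof of Theorem~\ref{thm:rings}]
Take $\mathcal S$ from Proposition~\ref{prop:MP}, and let $I=\{a\}$, $b=1$ and $\eps_j=\eps$. At $p_j$ put
\[
\sigma=\operatorname{tr}_G\partial_1G=\partial_1\log\Xi>0,\qquad k_\pm=\partial_1G(e_0\pm e_1,e_0\pm e_1).
\]
Then
\[
F_j=n\,\partial_1G(\partial_T,\partial_T)-\sigma,\qquad\partial_1G(\partial_T,\partial_T)=\tfrac14\big(k_+e^{2\beta_j}+k_-e^{-2\beta_j}\big)-\tfrac12\sigma .
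\]
The orbit of the Killing field $\partial_T$ through $p_j$ is a geodesic exactly when $\partial_1G(\partial_T,\partial_T)=0$. By hypothesis this happens for some value of $\beta_j$. At that value $F_j=-\sigma<0$. It also follows that $k_+>0$ or $k_->0$, so $F_j$ takes positive values too.

Choose for each $j$ an interval at whose ends $F_j$ has opposite signs, and take $\Lambda$ large. By Proposition~\ref{prop:force}, for small $\eps$ the function $c_j$ has opposite signs on the two corresponding faces of the product of these intervals. The Poincar\'e--Miranda theorem gives boosts for which $c=0$, and Proposition~\ref{prop:nonlin} provides the black Saturn. The convergence follows from \eqref{eq:g0}, \eqref{eq:proj} and elliptic regularity.
\end{proof}

\subsection{The phase diagram}
We use the following consequence of the invariance of the Brouwer degree. Suppose that continuous maps $\Phi_\eps$ from an open subset of $\R^m$ to $\R^m$ converge locally uniformly to a smooth map $\Phi$ with a nondegenerate zero. Then $\Phi_\eps$ has a nearby zero for every small $\eps$. Below, $I$ and $\Lambda$ are chosen so that \eqref{eq:adm} holds near the zero of $\Phi$.

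Let $\beta_*>0$ satisfy $n\sinh^2\beta_*=1$. By \eqref{eq:Fflat}, $\pm\beta_*$ are simple zeros of $F_j(a,0,\cdot)$.

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
Put $\gamma_*=(n+2)/(n+1)$. The mass can be adjusted by a dilation. So it suffices to realize given values $\mathbf j\in\R$ and $\theta\in(0,1)$ of the scale-invariant quantities $J/M^{\gamma_*}$ and $A/A_S(M)$. The constants $C_1,C_2,C_3$ below are positive and depend only on $n$.

\claim{1}{For $N\geqslant2$, every pair $(\mathbf j,\theta)$ is realized.}
Take $a=0$, $\eps_j^n=m_j\eps^n$ with $m_2=\dots=m_N=1$, and $b^{n+1}=\lambda\eps^n$. Then $\eps\ll b\ll1$. In the unknowns $(\beta_1,\dots,\beta_N,m_1,\lambda)$ consider
\[
\Phi_\eps=\Big(\big(\eps_j^{-2}c_j\big)_{j},\ \ \eps^{-n}\big(J-\mathbf j\,M^{\gamma_*}\big),\ \ \frac{A}{A_S(M)}-\theta\Big).
\]
Both $b^{n+2}$ and $M^{\gamma_*}$ are $o(\eps^n)$, and $\eps^{n+1}/b^{n+2}=O(\eps^{1/(n+1)})$. By Proposition~\ref{prop:force} and Lemma~\ref{lem:charges}, $\Phi_\eps$ converges locally uniformly to
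\[
\Phi=\bigg(\big(C_0F_j(0,0,\beta_j)\big)_j,\ \ C_1\sum_jm_jx_j^2\sinh2\beta_j,\ \ \Big(1+\frac{C_2}\lambda\sum_jm_jx_j\cosh^2\beta_j\Big)^{-\gamma_*}-\theta\bigg).
\]
Choose $\beta_1=-\beta_*$, $\beta_2=\dots=\beta_N=\beta_*$ and $m_1=x_1^{-2}\sum_{j\geqslant2}x_j^2$. Then the first $N+1$ components vanish. The last one increases from $-\theta$ to $1-\theta$, with positive derivative, as $\lambda$ runs over $(0,\infty)$. So $\Phi$ has a zero. Its Jacobian matrix there is triangular with nonzero diagonal. Hence $\Phi_\eps$ has a zero for every small $\eps$, and this zero is the required black Saturn.

\claim{2}{For $N=1$, the pair $(\mathbf j,\theta)$ is realized if $\theta\notin\{(1+a^2)^{-1/(n+1)}:a\in\mathcal S\}$.}
The excluded set is discrete in $(0,1)$. The metric $\bar g_{a,b}$ has area ratio $(1+a^2)^{-1/(n+1)}$. Its value $\mathbf j_0(a)$ of $J/M^{\gamma_*}$ is odd in $a$ and nonzero for $a\neq0$. There are two spins $\pm a_*\notin\mathcal S$ with area ratio $\theta$, and they are nonzero. Choose the sign so that $\mathbf j_0(a_*)\neq\mathbf j$.

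Take $\eps_1=\eps$ and $b^{n+2}=\lambda\eps^n$. Then $\eps^n=o(b^{n+1})$ and $\eps^{n+1}=o(b^{n+2})$. In the unknowns $(\beta_1,a,\lambda)$, the map
\[
\Phi_\eps=\Big(\eps^{-2}c_1,\ \ \frac A{A_S(M)}-\theta,\ \ \frac J{M^{\gamma_*}}-\mathbf j\Big)
\]
converges locally uniformly, for $a$ near $a_*$, to
\[
\Phi=\Big(C_0F_1(a,0,\beta_1),\ \ (1+a^2)^{-\frac1{n+1}}-\theta,\ \ \mathbf j_0(a)-\mathbf j+\frac{C_3\,x_1^2\sinh2\beta_1}{\lambda\,(1+a^2)^{\gamma_*}}\Big).
\]
Take $a=a_*$, and $\beta_1=\pm\beta_*$ with the sign of $\mathbf j-\mathbf j_0(a_*)$. Then exactly one $\lambda>0$ gives a zero of $\Phi$. The Jacobian matrix is again triangular, and its diagonal is nonzero because $a_*\neq0$. This proves Claim~2.

\medskip
In both cases the ratio $A_1/A_0$ is positive and tends to zero with $\eps$. Hence infinitely many of the solutions are pairwise non-isometric.
\end{proof}

\subsection{Thermal equilibrium}

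\begin{proof}[Proof of Theorem~\ref{thm:thermal}]
Take $N=1$, $\eps_1=\eps$, $b=\lambda\eps$ and $a=\sigma\eps$. Let $I$ be a compact neighborhood of $0$ disjoint from $\mathcal S$. By \eqref{eq:k0}, \eqref{eq:kj} and Proposition~\ref{prop:force}, the map
\[
(\beta_1,\lambda,\sigma)\longmapsto\big(\eps^{-2}c_1,\ \eps(\kappa_0-\kappa_1),\ \Omega_0-\Omega_1\big)
\]
converges locally uniformly to
\[
\Big(C_0F_1(0,0,\beta_1),\ \ \frac{n+1}{2\lambda}-\frac n{2\cosh\beta_1},\ \ \frac\sigma\lambda-\frac{\tanh\beta_1}{x_1}\Big).
\]
This map has a nondegenerate zero at
\[
\beta_1=\beta_*,\qquad\lambda=\frac{n+1}n\cosh\beta_*,\qquad\sigma=\frac{\lambda\tanh\beta_*}{x_1}.
\]
So for every small $\eps$ there is a black Saturn with $\kappa_0=\kappa_1$ and $\Omega_0=\Omega_1$. The ratio $A_0/A_1$ is comparable to $\eps$, so infinitely many of these solutions are pairwise non-homothetic.
\end{proof}

\end{document}
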